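\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{\bf Nearly Root-$n$ Estimation of Cox Model With Fixed Effects From a Single Terminal Event}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cox model in which every subject has its own intercept, arbitrarily related to the covariates, and can experience the event only once. Existing self-controlled methods for this model need a rare event or restrictions on the exposure process and the baseline hazard. We remove these requirements for external covariates with piecewise constant paths. We show that the regression coefficient is identified if and only if no combination of the covariates is the sum of a subject effect and a time effect. Our estimator uses complete cases only, and locates each of them by its followup time and by its distance from a change in the covariates. Ranks are used on the first axis and a polynomial kernel on the second. The estimator converges at rate $n^{-1/2}\log n$, with no moment condition on the intercepts and no smoothness of the cumulative baseline hazard beyond continuity. It is asymptotically normal and has a consistent sandwich variance estimator. We prove that this rate is minimax over the model, and that the root-$n$ rate is unattainable even when the baseline hazard is known.
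\end{abstract}

\section{Introduction}
\label{sec:intro}
In cohort studies of a terminal event, subjects differ in risk for reasons that are not recorded, and the same reasons often determine their exposures. When the event can recur, such confounding is removed by giving each subject its own intercept, or fixed effect, and stratifying the partial likelihood \citep{chamberlain,ridder}. When the event occurs only once, the stratified partial likelihood is constant, and two other families of methods are used. Frailty models treat the intercept as random and independent of the covariates \citep{elbers,hahn,brinch,hausman}, or describe the dependence through a second duration model \citep{abbring}. Self-controlled designs leave the intercept free and compare different periods in the life of each case. They include the case-crossover design \citep{maclure}, the case-time-control design \citep{suissa} and the self-controlled case series \citep{farrington,fw}.

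Both families have limitations. The first restricts the very dependence that causes confounding. In the second, the case series likelihood for a nonrecurrent event is a rare-event approximation, whose bias is studied by \cite{whitaker}. The case-crossover design needs exchangeability of exposures over time and has biases of its own \citep{vines,shahn}. \cite{allison} took up the general problem of fixed effects for nonrepeated events, and found that the case-crossover method fails when a covariate is monotone in time. \cite{farbmacher} showed that the usual linear within estimator is inconsistent. The closest positive result we know of is that of \cite{vdb}, who identify the instantaneous effect of a policy change from a discontinuity in the hazard, in the presence of unobserved heterogeneity. Their kernel estimators need smooth hazards and converge at nonparametric rates, which for second-order smoothing is $n^{-2/5}$. To our knowledge, it has remained open when the hazard ratio is identified under arbitrary fixed effects and an arbitrary baseline hazard, and how accurately it can then be estimated.

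Our use of complete cases follows an approach that \cite{wang} developed for longitudinal regression. They keep only subjects whose terminal event is observed, and index each measurement by two times: the followup time and the time remaining to the event. Inference is then based on an undersmoothed kernel estimator and a sandwich variance. A similar description applies to the moment $S$ at which a covariate changes. A complete case with event time $T$ is located by $T$ and by $T-S$. The baseline hazard acts along the first axis, while the covariate effect appears as a jump across the line $T-S=0$.

In this article, we answer both questions for external covariates with piecewise constant paths. The coefficient is identified under the same rank condition as in a linear model with subject and time effects, and not otherwise. Under that condition it can be estimated at rate $n^{-1/2}\log n$, and this rate is minimax. The main observation is that, once time is measured by ranks among suitable reference cases, the density of every subject's event time is analytic on each side of $S$. The bounds on this density depend neither on the fixed effect nor on the roughness of the baseline hazard.

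Several ingredients come from earlier work. Identification from a discontinuity is used by \cite{vdb}, and \cite{mccrary} estimates the jump of a density. Reference subjects are used to remove time trends by \cite{suissa}. Nearly parametric rates for analytic functions go back to \cite{ibragimov}; see \cite{artiles} for an interval. Exact and approximate elimination of fixed effects in panel data are developed by \cite{bonhomme} and \cite{dhaene}. Our expansion in the ranks is of the type introduced by \cite{chernoff}.

Section 2 describes the model and the estimator. Section 3 states the asymptotic normality, identification and lower bound results, whose complete proofs are in the Appendix. Section 4 works out an example, and Section 5 discusses the scope of the results.

\section{Modeling Strategy and Estimating Method}

\subsection{Fixed-effects Hazards Model}
Let $T$ be the terminal event time, $\bZ(t)$, $0<t\le\tau$, a $p$-vector of external covariates, and $\tau^*\le\tau$ the planned end of followup. Let $\cZ$ consist of the path $\bZ$, the time $\tau^*$, and an auxiliary random number that is independent of everything else. We consider the model
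\begin{align}
P(T>t\mid\nu,\cZ)=\exp\{-\nu\Lambda_Z(t)\},\qquad
\Lambda_Z(t)=\int_0^t\exp\{\bb_0^T\bZ(s)\}\,d\Lambda_0(s).
\label{eq:model}
\end{align}
Here $\Lambda_0$ is an unknown continuous nondecreasing function with $\Lambda_0(0)=0$, and $\nu\in[0,\infty)$ is the unobserved fixed effect. The joint distribution of $(\nu,\cZ)$ is unrestricted. In particular, both the exposure and the length of followup may depend on $\nu$ in any way. We observe $n$ independent copies $O_i$ of $(\cZ,T\wedge\tau^*,1\{T\le\tau^*\})$.

Estimation takes place in finitely many disjoint time windows $(a_j,b_j]$, $j=1,\dots,J$. We suppress $j$ when a single window is discussed. In each window, a rule based on $\cZ$ labels a subject as \emph{reference}, \emph{index}, or neither. Only subjects with $\tau^*\ge b$ are labeled. There are two types of window.
\begin{description}
\item[Type I.] A reference subject has $\bZ$ constant on $(a,b]$. An index subject has times $a\le S^-<S<S^+\le b$, determined by $\cZ$, such that $\bZ$ is constant on $(S^-,S]$ and on $(S,S^+]$.
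\item[Type II.] There is a fixed $s\in(a,b)$, and all labeled subjects have $\bZ$ constant on $(a,s]$ and on $(s,b]$. For index subjects, $(S^-,S,S^+)=(a,s,b)$.
\end{description}
Type I suits exposures that start or stop at individual times. Type II suits exposures that are updated for everyone at once. For an index subject, let $\bD=\bZ(S^+)-\bZ(S)$ be the change in the covariates.

A reference subject with $a<T\le b$ is a \emph{reference case}, and an index subject with $S^-<T\le S^+$ is an \emph{index case}. Denote these sets in window $j$ by $\mathcal R_j$ and $\mathcal D_j$, and let $\pi_j=P(i\in\mathcal R_j)$. The windows are disjoint, so a subject is a case at most once. No other subjects enter the estimator.

\subsection{Kernel Estimation on Two Time Axes}
In each window, we measure followup time by
\begin{align*}
G(t)=P(T\le t\mid\text{reference case}),\qquad a\le t\le b.
\end{align*}
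Given $(\nu,\cZ)$, the value $G(T)$ of an index subject has a subdensity $q^-$ on $(G(S^-),G(S))$ and a subdensity $q^+$ on $(G(S),G(S^+))$. Lemma \ref{lem:density} shows that both are analytic, and that
\begin{align}
q^+(G(S))=\exp(\bX^T\bt_0)\,q^-(G(S)).
\label{eq:jump}
\end{align}
Here $\bt_0$ consists of $\bb_0$ and one nuisance intercept $\gamma_j$ for each type II window. The vector $\bX$ is defined by $\bX^T\bt_0=\bD^T\bb_0$ in a type I window and $\bX^T\bt_0=\bD^T\bb_0+\gamma_j$ in a type II window. The ratio in (\ref{eq:jump}) does not involve $\nu$.

To estimate the two sides of (\ref{eq:jump}), we use the boundary kernel of order $k$,
\begin{align*}
K_k(v)=\sum_{r=0}^{k-1}(2r+1)P_r(1-2v),\qquad 0\le v\le1,
\end{align*}
where $P_r$ is the Legendre polynomial with $P_r(1)=1$. For an index case $i$, set $(d_i,E_i)=(1,S_i^+)$ if $T_i>S_i$, and $(d_i,E_i)=(-1,S_i^-)$ otherwise. Its weight is
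\begin{align}
w_i(G)=\frac{1}{|G(E_i)-G(S_i)|}\,K_k\left(\frac{G(T_i)-G(S_i)}{G(E_i)-G(S_i)}\right),
\label{eq:weight}
\end{align}
taken to be zero if the denominator vanishes. Let $\widehat G_j$ be the empirical distribution function of $\{T_l:l\in\mathcal R_j\}$. We define
\begin{align}
\widehat\bt=\argmin_{\bt\in\Theta}L_n(\bt),\qquad
L_n(\bt)=\frac2n\sum_{j=1}^J\sum_{i\in\mathcal D_j}w_i(\widehat G_j)\exp(-d_i\bX_i^T\bt/2),
\label{eq:estimator}
\end{align}
where $\Theta$ is a fixed closed ball. The first $p$ components of $\widehat\bt$ form $\widehat\bb$. The weights can be negative, but we show that $L_n$ is strongly convex on $\Theta$ with probability tending to one. For a binary exposure that is switched on in a type I window, an interior solution has the closed form
\begin{align*}
\exp(\widehat\beta)=\sum_{i:\,d_i=1}w_i(\widehat G)\Big/\sum_{i:\,d_i=-1}w_i(\widehat G).
\end{align*}

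\subsection{Kernel Order and Undersmoothing}
The order $k$ plays the role of an inverse bandwidth. The bias of (\ref{eq:estimator}) decreases geometrically in $k$, while its standard deviation is of order $kn^{-1/2}$. We require
\begin{align}
C_0\log n\le k\le(\log n)^2,
\label{eq:order}
\end{align}
where $C_0$ is a sufficiently large constant that depends only on the constants in the regularity conditions. The smallest such $k$ gives the optimal rate. If those constants are unknown, one can undersmooth by taking $k=\lceil\log n\,\log\log n\rceil$, which satisfies (\ref{eq:order}) for all large $n$ whatever their values.

\section{Asymptotic Properties}

\subsection{Asymptotic Normality of $\widehat\bt$}
We first introduce some notation. For a function $\eta$ on the window, let $\dot w_i(G)[\eta]$ be the derivative of $w_i(G+\epsilon\eta)$ at $\epsilon=0$. It is a linear combination of $\eta(S_i)$, $\eta(E_i)$ and $\eta(T_i)$, written out in (\ref{eq:wdot}). With $i\ne l$, define
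\begin{align*}
\bg_i(\bt)&=d_i\bX_i\exp(-d_i\bX_i^T\bt/2),\qquad \eta_l(t)=1\{T_l\le t\}-G(t),\\
\bx_i&=\sum_j1\{i\in\mathcal D_j\}\,\bg_i(\bt_0)\,w_i(G_j),\\
\bz_l&=\sum_j1\{l\in\mathcal R_j\}\,\pi_j^{-1}E\Big[1\{i\in\mathcal D_j\}\,\bg_i(\bt_0)\,\dot w_i(G_j)[\eta_l]\,\Big|\,T_l\Big],\\
\bH&=\sum_jE\big[1\{\text{index in window }j\}\,\bar q\,\bX\bX^T\big],\qquad \bar q=\{q^+(G(S))\,q^-(G(S))\}^{1/2},\\
\bV_k&=\bH^{-1}\big(E\bx_1\bx_1^T+E\bz_1\bz_1^T\big)\bH^{-1}.
\end{align*}
The term $\bx_i$ is the contribution of an index case, and $\bz_l$ accounts for the estimation of $G$.

\begin{theorem}\label{thm:normal}
Suppose that Conditions \ref{c:bounded}--\ref{c:rank} in Appendix \ref{sec:cond} and (\ref{eq:order}) hold. Then the eigenvalues of $\bV_k/k^2$ are bounded away from zero and infinity, and
\begin{align*}
n^{1/2}\bV_k^{-1/2}(\widehat\bt-\bt_0)\to_dN(\mathbf 0,\bI).
\end{align*}
This holds along every sequence of distributions that satisfy the conditions with the same constants. In particular, for $k=\lceil C_0\log n\rceil$ we have $\widehat\bb-\bb_0=O_p(n^{-1/2}\log n)$ uniformly over such distributions.
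\end{theorem}

\subsection{Sandwich Variance Estimator and Confidence Interval}
For $i\in\mathcal D_j$ and $l\in\mathcal R_j$, let
\begin{align*}
\widehat\bx_i=\bg_i(\widehat\bt)\,w_i(\widehat G_j),\qquad
\widehat\bz_l=\frac1{|\mathcal R_j|}\sum_{i\in\mathcal D_j}\bg_i(\widehat\bt)\,\dot w_i(\widehat G_j)\big[1\{T_l\le\cdot\}-\widehat G_j\big],
\end{align*}
and set these vectors to zero for all other subjects. With $\widehat\bH=\nabla^2L_n(\widehat\bt)$, the sandwich estimator is
\begin{align*}
\widehat\bV=\widehat\bH^{-1}\left\{\frac1n\sum_{i=1}^n\big(\widehat\bx_i\widehat\bx_i^T+\widehat\bz_i\widehat\bz_i^T\big)\right\}\widehat\bH^{-1}.
\end{align*}

\begin{theorem}\label{thm:sandwich}
Under the assumptions of Theorem \ref{thm:normal}, $\|\widehat\bV-\bV_k\|\to_p0$.
\end{theorem}

Thus $\widehat\beta_r\pm z_{\alpha/2}(\widehat\bV_{rr}/n)^{1/2}$ has asymptotic coverage $1-\alpha$, uniformly over the distributions in Theorem \ref{thm:normal}. The interval does not depend on $n$ except through $k$, so it can be computed from the cases alone.

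\subsection{Identification}
The next theorem shows that suitable windows exist whenever $\bb_0$ is identified at all.

\begin{theorem}\label{thm:ident}
Suppose that $\bZ$ is uniformly bounded, and that its paths are left-continuous step functions with finitely many jumps. Suppose also that $\Lambda_0$ is strictly increasing, and that $\nu>0$ and $P(\tau^*=\tau\mid\bZ)>0$ almost surely. Then $\bb_0$ is identified if and only if there is no $\ba\ne\mathbf 0$ such that, almost surely,
\begin{align}
\ba^T\bZ(t)=U+h(t)\quad\text{for all }0<t\le\tau,
\label{eq:collinear}
\end{align}
for a random variable $U$ and a nonrandom function $h$. When there is no such $\ba$, there are windows and labeling rules, depending only on the distribution of $\cZ$, under which Conditions \ref{c:bounded}--\ref{c:rank} hold for some constants.
\end{theorem}

Covariates that are monotone in time are allowed, and so are arbitrary trends and serial dependence in the exposures.

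\subsection{Lower Bounds}
We finally show that the logarithmic factor cannot be removed. The bounds apply to all estimators based on the whole cohort, and hold even when the fixed effects have light tails.

\begin{theorem}\label{thm:lower}
Let $\tau^*=\tau$, and fix $\bb^*$. Let $\bb_0$ range over $\|\bb_0-\bb^*\|\le1$, and let the conditional density of $\nu$ given $\bZ$ range over all densities between $e^{-\nu}/2$ and $3e^{-\nu}/2$. In each of the following settings there is $c>0$ such that, for all large $n$,
\begin{align*}
\inf_{\widetilde\bb}\ \sup P\big(\|\widetilde\bb-\bb_0\|\ge c\rho_n\big)\ge1/4.
\end{align*}
\begin{enumerate}
\item[(i)] The function $\Lambda_0$ is fixed and known, $\bZ$ is any fixed uniformly bounded process with finite expected total variation, and $\rho_n=(\log n/n)^{1/2}$.
\item[(ii)] We have $p=1$, $\tau=3$, $\beta^*\ne0$ and $Z(t)=B1\{t>2\}$, where $B$ is Bernoulli$(1/2)$. The supremum is also over all $\Lambda_0$ with $\sup_t|\Lambda_0(t)-t|\le1/4$, and $\rho_n=n^{-1/2}\log n$.
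\end{enumerate}
\end{theorem}

In setting (ii), take the type I window $(1,3]$, with reference subjects $B=0$ and index subjects $B=1$. All the distributions then satisfy Conditions \ref{c:bounded}--\ref{c:rank} with a common small constant $c_0$. Theorems \ref{thm:normal} and \ref{thm:lower} therefore show that $n^{-1/2}\log n$ is the minimax rate over the model defined by those conditions. Part (i) shows that no choice of step covariates with finite expected variation improves on this rate by more than a factor $(\log n)^{1/2}$.

\section{An Example}
The bias can be calculated exactly in setting (ii) of Theorem \ref{thm:lower}. Let $\Lambda_0(t)=t$, let $\nu$ be standard exponential, and let the hazard ratio be $e^{\beta_0}=2$. Then $G(t)=2-4/(1+t)$ and $G(2)=2/3$. After averaging over $\nu$, the subdensity of $G(T)$ for an index subject is $1/4$ to the left of $2/3$, and $8/(2+3u)^2$ to the right. For fixed $k$, the estimated hazard ratio therefore converges to
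\begin{align*}
\int_0^1\frac{32}{(4+v)^2}K_k(v)\,dv .
\end{align*}
For $k=1,2,3,4$ this equals $1.600$, $1.956$, $1.996$ and $1.9997$, respectively.

The estimator with $k=1$ is the odds ratio of the table of cases by group and period, which is the comparison justified by the rare-event approximation. It is too small because the exposure depletes the frail subjects more quickly. In this example, each additional order reduces the error more than ninefold.

\section{Discussion}
We have shown that a single terminal event per subject suffices to estimate a Cox model with unrestricted fixed effects, at a logarithmic cost. Our analysis differs from that of \cite{wang} in two respects. First, the smoothness that they assume for their coefficient functions is here a consequence of the model. Second, the event time is our response and not a regressor, so censoring is not ignorable for free. We allow it to depend on the fixed effect, but it must be planned. Unplanned loss to followup is not covered.

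The covariate schedule must be known even for a subject who dies before $S$. This holds for environmental exposures, for announced policy changes and for planned treatment switches. It also holds for the end of a risk period of fixed length, if the time origin is placed after the exposure that starts the period. The method relies on the effect changing at the recorded time, as it does in model (\ref{eq:model}).

Two questions are left open. The sharp lower bound uses a common switching time, and for a given staggered design our upper and lower bounds differ by the factor $(\log n)^{1/2}$. We also give no upper bound for covariates whose paths vary continuously.

\appendix
\section{Appendix}

\subsection{Regularity Conditions}
\label{sec:cond}
For some $c_0>0$, we assume the following in every window.
\begin{enumerate}
\item $\sup_t\|\bZ(t)\|\le1/c_0$ and $\|\bb_0\|\le1/c_0$. The ball $\Theta$ contains the unit ball centered at $\bt_0$.\label{c:bounded}
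\item $\Lambda_0(a)\ge c_0$ and $\Lambda_0(b)\le1/c_0$. For index subjects, $\Lambda_0(S)-\Lambda_0(S^-)\ge c_0$ and $\Lambda_0(S^+)-\Lambda_0(S)\ge c_0$.\label{c:baseline}
\item $\pi_j\ge c_0$.\label{c:ref}
\item $\sum_jE[1\{i\in\mathcal D_j\}\bX_i\bX_i^T]\succeq c_0\bI$.\label{c:rank}
\end{enumerate}

Remark: Condition \ref{c:baseline} says that some baseline hazard accrues before the window and on both sides of a switch. The hazard before the window removes very frail subjects, which is why no moment of $\nu$ is needed. Conditions \ref{c:ref} and \ref{c:rank} ask for a positive fraction of cases of each kind. Lemma \ref{lem:density} gives $|\gamma_j|\le2/c_0^2$, so one ball $\Theta$ serves for all distributions with the same $c_0$.

Below, $c$ and $C$ are positive constants that may change from line to line. In Lemma \ref{lem:density} and in the proofs of Theorems \ref{thm:normal} and \ref{thm:sandwich}, they depend only on $c_0$, $p$, $J$ and $\Theta$.

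\subsection{Technical Lemmas}
The first lemma collects classical facts about polynomials; see \citet[Chapters 4 and 7]{devore}.

\begin{lemma}\label{lem:poly}
Let $I$ be a fixed compact interval of positive length.
\begin{enumerate}
\item[(a)] For every polynomial $Q$ of degree less than $k$, $\int_0^1K_kQ=Q(0)$. Also $\int_0^1K_k^2=K_k(0)=k^2$, and on $[0,1]$ we have $|K_k|\le k^2$, $|K_k'|\le2k^4$ and $|K_k''|\le4k^6$.
\item[(b)] Suppose $f$ is real on $I$, and analytic and bounded by $M$ on a fixed complex neighborhood of $I$. Then for each $m\ge1$ there is a real polynomial $Q$ of degree at most $m$ with $|f-Q|+|f'-Q'|\le CMe^{-cm}$ on $I$.
\item[(c)] Suppose $|f|\le M$ on $I$ and $f$ has total variation $W$. Then its squared $L^2(I)$ distance from the polynomials of degree less than $m$ is at most $CMW/m$.
\item[(d)] If a polynomial of degree $m$ is bounded by $M$ on $I$, then the absolute values of its coefficients sum to at most $C^{m+1}M$.
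\end{enumerate}
\end{lemma}

Part (a) follows from orthogonality and Markov's inequality for derivatives. Part (b) is Bernstein's theorem applied to $f'$. Part (c) is Jackson's theorem in $L^2$, since the squared $L^2$ modulus of continuity of $f$ at $\delta$ is at most $2MW\delta$. Part (d) follows from Bernstein's bound on the growth of a polynomial away from $I$ and Cauchy's estimates.

\begin{lemma}\label{lem:density}
Under Conditions \ref{c:bounded}--\ref{c:rank}, the following hold for index subjects.
\begin{enumerate}
\item[(a)] The two intervals on which $q^-$ and $q^+$ are defined have length at least $c$. Each of $q^\pm$ extends to an analytic function, bounded by $C$, on the set of complex points within distance $c$ of its interval.
\item[(b)] Equation (\ref{eq:jump}) holds, with nonrandom $\gamma_j$ satisfying $|\gamma_j|\le2/c_0^2$.
\item[(c)] There is a constant $\kappa>0$ such that $q^\pm\ge c$ on their intervals whenever $\kappa\le\nu\le1/\kappa$, and
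\begin{align*}
\sum_jE\big[1\{\text{index in window }j,\ \kappa\le\nu\le1/\kappa\}\bX\bX^T\big]\succeq c\bI.
\end{align*}
In particular, $c\bI\preceq\bH\preceq C\bI$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a subject has $\bZ=\mathbf z$ on $(t_1,t_2]\subset(a,b]$, and put $\lambda=\exp(\bb_0^T\mathbf z)$. Since $\Lambda_0$ is continuous, (\ref{eq:model}) shows that on the event $t_1<T\le t_2$ the variable $\Lambda_0(T)$ has conditional subdensity
\begin{align}
\varphi(x)=\nu\lambda\exp\big[-\nu\{\Lambda_Z(t_1)+\lambda(x-\Lambda_0(t_1))\}\big],\qquad\Lambda_0(t_1)<x<\Lambda_0(t_2).
\label{eq:phi}
\end{align}
Conditions \ref{c:bounded} and \ref{c:baseline} give $\Lambda_Z(t_1)\ge c$ and $c\le\lambda\le C$. Hence the expression in braces has real part at least $c/2$ for complex $x$ within a small fixed distance of the interval. For such $x$,
\begin{align}
|\varphi(x)|\le C\nu e^{-c\nu/2}\le C\qquad\text{for every }\nu\ge0.
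\label{eq:phibound}
\end{align}

Next, $P(a<T\le b\mid\nu,\cZ)\le\min(C\nu,e^{-c\nu})$, which is at most $C\kappa$ when $\nu\notin[\kappa,1/\kappa]$. Fix $\kappa$ so small that Conditions \ref{c:ref} and \ref{c:rank} still hold, with $c_0/2$, after restricting to $\nu\in[\kappa,1/\kappa]$. This gives the matrix inequality in (c). For such $\nu$ we also have $\varphi\ge c$ on the real interval.

Call the whole window a \emph{piece} if it is of type I, and call each of $(a,s]$ and $(s,b]$ a piece if it is of type II. Reference subjects have constant covariates on each piece. Therefore $G=\Gamma\circ\Lambda_0$, where $\Gamma$ is continuous and, over each piece,
\begin{align*}
\Gamma'(x)=\pi^{-1}E[1\{\text{reference}\}\varphi(x)].
\end{align*}
By (\ref{eq:phibound}), the right side is analytic and bounded by $C$ within a fixed distance of the image of the piece. By the choice of $\kappa$, it is at least $c$ on that image. With Condition \ref{c:baseline}, this gives the lower bound on the lengths in (a).

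Cauchy's estimates bound $\Gamma''$. So, around each real point, $\Gamma$ has an analytic inverse $\Phi$ on a disc of fixed radius, and $|\Phi'|\le C$ there. For a given piece these local inverses agree on overlaps, because they agree on the real interval. On that interval $\Phi'\ge c$.

Each of $(S^-,S]$ and $(S,S^+]$ lies in one piece. Let $\varphi^-$ and $\varphi^+$ be the corresponding functions (\ref{eq:phi}). Then $q^\pm(u)=\varphi^\pm(\Phi(u))\Phi'(u)$, which proves (a) and the rest of (c).

At $x=\Lambda_0(S)$ we have $\varphi^+(x)=\exp(\bb_0^T\bD)\varphi^-(x)$. In a type I window the two sides use the same $\Phi$, which gives (\ref{eq:jump}). In a type II window, (\ref{eq:jump}) holds with $e^{-\gamma_j}=\Gamma'(x+)/\Gamma'(x-)$ at $x=\Lambda_0(s)$. This ratio is a weighted mean of $\exp[\bb_0^T\{\bZ(b)-\bZ(s)\}]$ over reference subjects, so $|\gamma_j|\le2/c_0^2$.
\end{proof}

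The last lemma supplies the perturbations for the lower bounds. Write $\cL(x)=1/(1+x)$ for the Laplace transform of the density $e^{-\nu}$, and let $y(x)=2/(2+x)$.

\begin{lemma}\label{lem:laplace}
Let $\Pi$ be a polynomial of degree at most $m$ with $\Pi(1)=0$, whose coefficients have absolute sum at most $M$, where $M\ge1$. Put $N=2^{m+1}M$ and $R(x)=y(x)\Pi(y(x))$. Then $|R^{(r)}(x)|\le r!\,N$ for $x\ge0$ and $r\ge0$. If $|\epsilon|N\le1/2$, then $\cL+\epsilon R$ is the Laplace transform of a probability density lying between $e^{-\nu}/2$ and $3e^{-\nu}/2$.
\end{lemma}

\begin{proof}
For $r\ge1$, the function $y(x)^r$ is the Laplace transform of $2^r\nu^{r-1}e^{-2\nu}/(r-1)!$, which is at most $2^re^{-\nu}$. Thus $R$ is the transform of a function bounded in absolute value by $Ne^{-\nu}$. The integral of that function is $R(0)=\Pi(1)=0$. Both claims follow.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:normal}--\ref{thm:lower}}
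We write $r_n$ for any quantity that is $O_p\{(\log n)^Cn^{-1/2}\}$ for some fixed $C$. Then $r_n^2=o_p(n^{-1/2})$, and by (\ref{eq:order}) any fixed power of $k$ can be absorbed into $r_n$.

\subsubsection{Proof of Theorem \ref{thm:normal}: Asymptotic Normality}
We first treat $G$ as known. Fix $(\nu,\cZ)$ for an index subject, and fix one side $d=\pm1$ with endpoint $E$. Put
\begin{align*}
u_0=G(S),\qquad u_1=G(E),\qquad \Delta=u_1-u_0,\qquad \tilde q(v)=q^\pm(u_0+\Delta v).
\end{align*}
On the event that the subject is a case on this side, the conditional first and second moments of $w(G)$ are
\begin{align*}
\int_0^1K_k\tilde q\qquad\text{and}\qquad|\Delta|^{-1}\int_0^1K_k^2\tilde q.
\end{align*}
By Lemmas \ref{lem:density}(a) and \ref{lem:poly}(b), $\tilde q$ is uniformly within $Ce^{-ck}$ of a polynomial of degree less than $k$. Since $\int_0^1|K_k|\le k$, Lemma \ref{lem:poly}(a) gives
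\begin{align}
\Big|\int_0^1K_k\tilde q-q^\pm(u_0)\Big|\le Cke^{-ck}\le C/n,
\label{eq:bias}
\end{align}
where the last inequality determines $C_0$. By (\ref{eq:jump}), $q^\pm(u_0)=\bar q\exp(\pm\bX^T\bt_0/2)$, so the two sides cancel in $E\bx_1$ up to the error in (\ref{eq:bias}). Together with Lemma \ref{lem:density}(c) and $\int_0^1K_k^2=k^2$, this yields
\begin{align}
\|E\bx_1\|\le C/n,\qquad ck^2\bI\preceq E\bx_1\bx_1^T\preceq Ck^2\bI,\qquad\|\bx_1\|\le Ck^2.
\label{eq:xi}
\end{align}

We next account for the estimation of $G$. By Condition \ref{c:ref}, $|\mathcal R_j|/n=\pi_j+O_p(n^{-1/2})$, and by the Dvoretzky--Kiefer--Wolfowitz inequality, $\sup|\widehat G_j-G_j|=O_p(n^{-1/2})$. Regard (\ref{eq:weight}) as a function of $(u_0,u_1,u)$, where $u=G(T)$. Consider the convex set on which $|u_1-u_0|\ge c/2$, the sign of $u_1-u_0$ is fixed, and $u$ lies between $u_0$ and $u_1$. On this set the first derivatives of the weight are bounded by $Ck^4$, and the second derivatives by $Ck^6$. With probability tending to one, the triples computed from $G$ and from $\widehat G$ both lie in the set for every index case. Hence, uniformly in $i$,
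\begin{align}
w_i(\widehat G)=w_i(G)+\dot w_i(G)[\widehat G-G]+r_n^2,\qquad w_i(\widehat G)-w_i(G)=r_n.
\label{eq:taylor}
\end{align}

In window $j$, let
\begin{align*}
\mathbf m(O_i,O_l)=1\{i\in\mathcal D_j,\ l\in\mathcal R_j\}\,\bg_i(\bt_0)\,\dot w_i(G)[\eta_l].
\end{align*}
This kernel is bounded by $Ck^4$, vanishes for $i=l$, and has mean zero given $O_i$. Since $\widehat G-G=|\mathcal R_j|^{-1}\sum_{l\in\mathcal R_j}\eta_l$, the linear term in (\ref{eq:taylor}) contributes
\begin{align*}
\frac n{|\mathcal R_j|}\cdot\frac1{n^2}\sum_{i\ne l}\mathbf m(O_i,O_l)
\end{align*}
to $-\nabla L_n(\bt_0)$. In the Hoeffding decomposition of the normalized double sum, the projection on $O_i$ vanishes and the degenerate part is $O_p(k^4/n)$. Summing over windows, we obtain
\begin{align}
-\nabla L_n(\bt_0)=\frac1n\sum_{i=1}^n(\bx_i+\bz_i)+r_n^2,\qquad E\bz_1=\mathbf 0.
\label{eq:linear}
\end{align}

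The bound $Ck^4$ is too crude for $\bz_l$, so we now improve it. The variable $U=G(T_l)$ is uniform for a reference case. Outside a null set of values of $T_l$, we have $\eta_l(t)=\tilde\eta(G(t))$ for all $t$, where $\tilde\eta(u)=1\{U\le u\}-u$. With $v=(G(T)-u_0)/\Delta$, differentiation of (\ref{eq:weight}) gives
\begin{align}
\dot w(G)[\eta]=\frac{K_k'(v)\{\eta(T)-(1-v)\eta(S)-v\eta(E)\}-K_k(v)\{\eta(E)-\eta(S)\}}{|\Delta|\,\Delta}.
\label{eq:wdot}
\end{align}
Take $\eta=\eta_l$, and integrate over $T$ on one side, keeping $(\nu,\cZ)$ and $U$ fixed. The result is
\begin{align}
\frac1\Delta\int_0^1\big[K_k'(v)\delta(v)-K_k(v)\{\tilde\eta(u_1)-\tilde\eta(u_0)\}\big]\tilde q(v)\,dv,
\label{eq:parts}
\end{align}
where $\delta(v)=\tilde\eta(u_0+\Delta v)-(1-v)\tilde\eta(u_0)-v\tilde\eta(u_1)$.

Let $v_0=(U-u_0)/\Delta$, which almost surely differs from $0$ and $1$. If $v_0\notin(0,1)$, then $\delta=0$. Otherwise $\delta(v)=\pm(1\{v>v_0\}-v)$ for $v\ne v_0$. In both cases $\delta(0)=\delta(1)=0$, so integration by parts produces no boundary terms. Since $\tilde q$ and $\tilde q'$ are bounded, (\ref{eq:parts}) is at most
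\begin{align*}
C\big(|K_k(v_0)|\,1\{0<v_0<1\}+k\big)
\end{align*}
in absolute value. The square of this bound has mean at most $Ck^2$ over $U$. Jensen's inequality then gives
\begin{align}
E\|\bz_1\|^2\le Ck^2,\qquad\|\bz_1\|\le Ck^2.
\label{eq:zeta}
\end{align}

At most one of $\bx_i$ and $\bz_i$ is nonzero. So the covariance matrix of their sum is $E\bx_1\bx_1^T+E\bz_1\bz_1^T+O(n^{-2})$, whose eigenvalues are of exact order $k^2$ by (\ref{eq:xi}) and (\ref{eq:zeta}). With Lemma \ref{lem:density}(c), this proves the claim about $\bV_k$. The summands in (\ref{eq:linear}) are bounded by $Ck^2=o(kn^{1/2})$, so Lindeberg's theorem applies to the standardized sum.

It remains to pass from the gradient to the estimator. We claim that, uniformly on $\Theta$,
\begin{align}
\nabla^2L_n(\bt)=\sum_jE\Big[1\{\text{index in window }j\}\,\bar q\,\bX\bX^T\cosh\{\bX^T(\bt-\bt_0)/2\}\Big]+r_n.
\label{eq:hessian}
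\end{align}
Indeed, replacing $\widehat G$ by $G$ costs $r_n$ by (\ref{eq:taylor}). Replacing the sample mean by its expectation costs $r_n$ uniformly in $\bt$, as one sees by expanding the exponential in a power series and bounding the variance of each coefficient. Finally, (\ref{eq:bias}) evaluates the expectation.

The main term in (\ref{eq:hessian}) is Lipschitz in $\bt$, equals $\bH$ at $\bt_0$, and is at least $\bH\succeq c\bI$ everywhere. Thus $L_n$ is strongly convex on $\Theta$ with probability tending to one. As $\nabla L_n(\bt_0)=r_n$, the minimizer satisfies $\widehat\bt-\bt_0=r_n$ and is interior. A Taylor expansion gives
\begin{align*}
\widehat\bt-\bt_0=\bH^{-1}\frac1n\sum_{i=1}^n(\bx_i+\bz_i)+r_n^2,
\end{align*}
and the theorem follows. Every bound above depends only on the stated constants, so the argument applies along any sequence of distributions. \qed

\subsubsection{Proof of Theorem \ref{thm:sandwich}: Consistency of the Sandwich Variance Estimator}
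By (\ref{eq:hessian}), $\widehat\bH=\bH+r_n$. By (\ref{eq:taylor}), $\max_i\|\widehat\bx_i-\bx_i\|=r_n$. In $\widehat\bz_l$, replace $\widehat\bt$, $\widehat G_j$ and $|\mathcal R_j|/n$ by $\bt_0$, $G_j$ and $\pi_j$. The derivative bounds preceding (\ref{eq:taylor}) show that this costs $r_n$, uniformly in $l$. What remains is the sum over windows of $(n\pi_j)^{-1}\sum_i\mathbf m(O_i,O_l)$.

Given $O_l$, the terms with $i\ne l$ are independent and bounded by $Ck^4$. The remaining expression therefore differs from $\bz_l$ by $O(k^8/n)$ in mean square. Hence $n^{-1}\sum_l\|\widehat\bz_l-\bz_l\|^2=r_n^2$. Since $\bx_i$ and $\bz_i$ are bounded by $Ck^2$, the Cauchy--Schwarz and Chebyshev inequalities give
\begin{align*}
\frac1n\sum_{i=1}^n\big(\widehat\bx_i\widehat\bx_i^T+\widehat\bz_i\widehat\bz_i^T\big)=E\bx_1\bx_1^T+E\bz_1\bz_1^T+r_n.
\end{align*}
Thus $\widehat\bV-\bV_k=r_n$. \qed

\subsubsection{Proof of Theorem \ref{thm:ident}: Identification}
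If (\ref{eq:collinear}) holds, we may take $U=\ba^T\bZ(0+)$, and $h$ is then a bounded step function. The triple $(\bb_0+\ba,\ \nu e^{-U},\ e^{-h}d\Lambda_0)$ gives the same distribution of the data as $(\bb_0,\nu,d\Lambda_0)$. So $\bb_0$ is not identified.

Now suppose that (\ref{eq:collinear}) fails for every $\ba\ne\mathbf 0$. Write $\bD(t)=\bZ(t+)-\bZ(t)$ for $0<t<\tau$. Paths have finitely many jumps, so the set $\mathcal S$ of times at which a jump occurs with probability one is finite. For the same reason, only countably many times carry a jump with positive probability. We choose all window endpoints other than $\tau$ outside this countable set.

Let $\mathcal V_0$ be the smallest subspace that almost surely contains all $\bD(t)$ with $t\notin\mathcal S$. For $s\in\mathcal S$, let $\mathcal V_s$ be the range of the covariance matrix of $\bD(s)$. If $\ba$ is orthogonal to all these subspaces, then $\ba^T\bZ$ has no jumps outside $\mathcal S$ and has nonrandom jumps on $\mathcal S$. It then has the form (\ref{eq:collinear}), so $\ba=\mathbf 0$. Hence the subspaces together span $\mathbb R^p$.

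We label only subjects with $\tau^*=\tau$. By assumption, this does not change the null sets of the distribution of $\bZ$. For small $\epsilon>0$, take the type II windows $(s-\epsilon,s+\epsilon]$, $s\in\mathcal S$. Subjects with no other jump in such a window receive one of the two labels by a fair coin. The probability of having no other jump increases to one as $\epsilon\downarrow0$. So for small $\epsilon$, the covariance matrix of $\bD(s)$ among index subjects has range $\mathcal V_s$.

Similarly, for small $\epsilon$ the jumps that occur in the compact set
\begin{align*}
[\epsilon,\tau]\setminus\bigcup_{s\in\mathcal S}(s-\epsilon,s+\epsilon)
\end{align*}
span $\mathcal V_0$. Each point of this set has a neighborhood that is free of jumps with positive probability. By compactness, the set can be divided, up to endpoints, into finitely many type I windows with the same property.

In each of these windows, the subjects without a jump are the reference subjects. For any other subject, select one of its jumps in the window at random and call its time $S$. Let $S^\pm$ be the adjacent jump times, or the ends of the window if there are none. Label the subject as index if both $S-S^-$ and $S^+-S$ are at least $\epsilon'$. For small $\epsilon'>0$, the selected jumps still span $\mathcal V_0$.

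This construction depends only on the distribution of $\cZ$. Condition \ref{c:bounded} holds for small $c_0$ and large $\Theta$. Condition \ref{c:baseline} holds because $\Lambda_0$ is continuous and strictly increasing. Given $(\nu,\cZ)$, every interval has positive probability of containing $T$, which gives Condition \ref{c:ref}.

For Condition \ref{c:rank}, suppose that $\bX^T\bt=0$ almost surely for index cases. Then the first $p$ components of $\bt$ are orthogonal to $\mathcal V_0$ and to every $\mathcal V_s$, so they vanish. The remaining components then vanish too. The matrix in Condition \ref{c:rank} is therefore positive definite.

Finally, if two parameter values give the same distribution of the data, the same windows and rules are valid for both. Theorem \ref{thm:normal}, with $k=\lfloor(\log n)^2\rfloor$ and a large $\Theta$, provides one estimator that is consistent under both. Their regression coefficients must coincide. \qed

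\subsubsection{Proof of Theorem \ref{thm:lower}: Lower Bounds}
Constants may now depend on the fixed quantities in the theorem. In each setting we construct distributions $P_0$ and $P_\epsilon$ of one observation, whose coefficients differ by at least a constant multiple of $\rho_n$, such that $n\chi^2(P_\epsilon,P_0)\le\log2$. The total variation distance between the $n$-fold products is then at most $1/2$, and Le Cam's two-point argument gives the result. Under $P_0$, the coefficient is $\bb^*$, and $\nu$ is standard exponential and independent of $\bZ$.

\emph{Setting (i).} Fix a unit vector $\ba$. Compute $\Lambda_Z$ with the coefficient $\bb^*$, and let $x^*>0$ be a nonrandom upper bound for $\Lambda_Z(\tau)$. For each path, define $\psi$ on $[0,x^*]$ by
\begin{align*}
\psi(\Lambda_Z(t))=\int_0^t\ba^T\bZ\,d\Lambda_Z,
\end{align*}
and let $\psi$ be constant beyond $\Lambda_Z(\tau)$. Then $\psi(0)=0$, and $\psi'$ is bounded with total variation at most $C(1+W)$, where $W$ is the total variation of the path.

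Put $R^*=-\cL'\psi$, and define $\Pi^*$ on $[y(x^*),1]$ by $R^*(x)=y(x)\Pi^*(y(x))$. Then $\Pi^*(1)=0$, and the derivative of $\Pi^*$ is bounded with total variation at most $C(1+W)$. Let $\Pi(1)=0$, and let $\Pi'$ be the $L^2$ projection of that derivative on the polynomials of degree less than $k$. The polynomial $\Pi$ depends measurably on the path and is bounded by $C$ on the interval. By Lemma \ref{lem:poly}(d), Lemma \ref{lem:laplace} applies with $N\le C^k$ for every path. By Lemma \ref{lem:poly}(c), the resulting function $R$ satisfies
\begin{align}
\sup_{[0,x^*]}|R-R^*|^2+\int_0^{x^*}\{(R-R^*)'\}^2\le C(1+W)/k.
\label{eq:approx1}
\end{align}

Under $P_\epsilon$, let the coefficient be $\bb^*+\epsilon\ba$, and let $\nu$ given the path have Laplace transform $\cL+\epsilon R$. With $x=\Lambda_Z(t)$, the integral in (\ref{eq:model}) becomes $x+\epsilon\psi(x)+O(\epsilon^2)$. The conditional density of $T$ with respect to $d\Lambda_Z$ is therefore
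\begin{align*}
&-(\cL'+\epsilon R')\big(x+\epsilon\psi(x)+O(\epsilon^2)\big)\,e^{\epsilon\psi'(x)}\\
&\qquad=-\cL'(x)-\epsilon(R-R^*)'(x)+O(\epsilon^2N).
\end{align*}
Likewise, the conditional probability of $T>\tau$ is $\cL+\epsilon(R-R^*)+O(\epsilon^2N)$, evaluated at $\Lambda_Z(\tau)$. Both $-\cL'$ and $\cL$ are bounded below on $[0,x^*]$. Hence (\ref{eq:approx1}) and $EW<\infty$ give
\begin{align*}
\chi^2(P_\epsilon,P_0)\le C(\epsilon^2/k+\epsilon^4N^2).
\end{align*}
Take $k=\lfloor c_1\log n\rfloor$, with $c_1$ so small that $N\le n^{1/8}$, and take $\epsilon=c_2(k/n)^{1/2}$. Then $\epsilon N\to0$ and $n\chi^2\le Cc_2^2+o(1)$. A small $c_2$ proves (i).

\emph{Setting (ii).} Let $\lambda=e^{\beta^*}\ne1$, and let $\Lambda_0(t)=t$ under $P_0$. Define
\begin{align*}
Q(v)=k^{-2}\int_0^vK_k=v+\sum_{r=2}^kQ_rv^r.
\end{align*}
By Lemma \ref{lem:poly}(a), $\int_0^1(Q')^2=k^{-2}$ and $\sup_{[0,1]}|Q|\le1/k$. By Lemma \ref{lem:poly}(d), $\sum_r|Q_r|\le C^k$. The polynomial
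\begin{align*}
A(v)=\sum_{r=2}^k\frac{\lambda Q_r}{\lambda-\lambda^r}\,v^r
\end{align*}
solves the linearized Schr\"oder equation
\begin{align}
\lambda v+\lambda A(v)-A(\lambda v)=\lambda Q(v).
\label{eq:schroder}
\end{align}
Since $|\lambda-\lambda^r|\ge\lambda|1-\lambda|$ for $r\ge2$, the coefficients of $A$ also have absolute sum at most $C^k$.

Consider $A(x-2)/\{(1+x)^2y(1-y)\}$ as a function of $y=y(x)$, for $x\in[2,3+\lambda]$. The range of $y$ is $[2/(5+\lambda),1/2]$, and the function is analytic and bounded by $C^k$ on a fixed complex neighborhood of this range. Approximate it as in Lemma \ref{lem:poly}(b) by a polynomial $\Pi_1$ whose degree is a large constant multiple of $k$, and set $\Pi(y)=(1-y)\Pi_1(y)$. By Lemma \ref{lem:poly}(d), Lemma \ref{lem:laplace} applies with $N\le C^k$. The function $\phi(x)=(1+x)^2R(x)=-R(x)/\cL'(x)$ then satisfies
\begin{align}
|\phi(x)-A(x-2)|+|\phi'(x)-A'(x-2)|\le1/k,\qquad2\le x\le3+\lambda.
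\label{eq:approx2}
\end{align}

Under $P_\epsilon$, let the hazard ratio be $\lambda(1+\epsilon)$, and let $\nu$ be independent of $Z$ with Laplace transform $\cL_\epsilon=\cL+\epsilon R$. Define the cumulative baseline hazard $\Lambda_\epsilon$ by
\begin{align}
\cL_\epsilon(\Lambda_\epsilon(t))=\cL(t),\qquad0\le t\le3.
\label{eq:clock}
\end{align}
It is continuous and strictly increasing, with $\Lambda_\epsilon(0)=0$. By (\ref{eq:clock}), the survival function does not depend on $\epsilon$ when $B=0$, nor when $B=1$ and $t\le2$. For $B=1$ and $t=2+v$, $0\le v\le1$, it equals
\begin{align*}
F_\epsilon(v)=\cL_\epsilon\big(\Lambda_\epsilon(2)+\lambda(1+\epsilon)\{\Lambda_\epsilon(2+v)-\Lambda_\epsilon(2)\}\big).
\end{align*}
Differentiating (\ref{eq:clock}) shows that $\partial_\epsilon\Lambda_\epsilon=\phi$ at $\epsilon=0$. Using $R=-\cL'\phi$, we find that the derivative of $F_\epsilon$ at $\epsilon=0$ is
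\begin{align*}
\dot F(v)=\cL'(2+\lambda v)\Big[\lambda v+\lambda\{\phi(2+v)-\phi(2)\}-\{\phi(2+\lambda v)-\phi(2)\}\Big].
\end{align*}
By (\ref{eq:schroder}) and (\ref{eq:approx2}), the bracket equals $\lambda Q(v)$ up to an error whose value and derivative are $O(1/k)$. Therefore
\begin{align}
\sup_{[0,1]}|\dot F|^2+\int_0^1(\dot F')^2\le C/k^2.
\label{eq:score}
\end{align}

To bound the remainder, write $\epsilon R=\mu R/N$ and $1+\epsilon=1+\mu/N$, where $\mu=\epsilon N$. The derivatives of $R/N$ of each fixed order are bounded uniformly in $k$. For $|\mu|\le1/2$, Lemma \ref{lem:laplace} gives $|\cL_\epsilon'|\ge|\cL'|/2$ and $\cL_\epsilon\le3\cL/2$, and the latter implies $\Lambda_\epsilon\le5$. Implicit differentiation of (\ref{eq:clock}) shows that the derivatives of $\Lambda_\epsilon$ and $F_\epsilon$ up to order three, in $\mu$ and time, are bounded by a constant. Consequently $\sup_t|\Lambda_\epsilon(t)-t|\le C\epsilon N$. Also $F_\epsilon-F_0-\epsilon\dot F$ and its derivative in $v$ are $O(\epsilon^2N^2)$.

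Both $-F_0'$ and $F_0(1)$ are bounded below, so (\ref{eq:score}) gives
\begin{align*}
\chi^2(P_\epsilon,P_0)\le C(\epsilon^2/k^2+\epsilon^4N^4).
\end{align*}
Take $k=\lfloor c_1\log n\rfloor$ with $N\le n^{1/8}$, and take $\epsilon=c_2kn^{-1/2}$. Then $\epsilon N\to0$, so $P_\epsilon$ belongs to the stated class for large $n$, and $n\chi^2\le Cc_2^2+o(1)$. The two coefficients differ by $\log(1+\epsilon)$, which is of order $n^{-1/2}\log n$. A small $c_2$ proves (ii). \qed

\end{document}
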